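\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\title{Twisted cohomology of reductive groups over perfectoid rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Pro}{Proposition}
\newtheorem{Le}[Pro]{Lemma}
\newtheorem{Th}[Pro]{Theorem}
\newtheorem{Co}[Pro]{Corollary}
\newtheorem{Exm}[Pro]{Example}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\N{{\mathbb N}}
\def\F{{\mathbb F}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\H{{\mathsf H}}
\def\hom{\mathop{\sf Hom}\nolimits}
\def\Sym{\mathop{\sf Sym}\nolimits}
\let\bu\bullet
\let\t\otimes

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group, $M$ an algebraic representation
and $R$ a perfectoid ring without $p$-torsion. We prove that
$\H^\bu(G(R),M\t R)[1/p]$ is a free module over
$\H^\bu(G(R),R)[1/p]$, and that the degrees of the generators are
twice Kostant's generalized exponents of $M$. Here cochains are
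uniformly continuous. There is no restriction on the degree, the
rank or the prime. We also prove a companion result with
coefficients in characteristic $p$, in which generic cohomology
takes the place of Kostant's generators.
\end{abstract}

\maketitle

\section{Introduction}
MacLane homology measures the effect of twisting the coefficients in
the homology of general linear groups. By \cite{PW,DM} and a theorem
of Scorichenko (see \cite{FP}), the homology of $GL_\infty(R)$ with
polynomial coefficients is assembled from two pieces, the untwisted
homology and the MacLane homology of $R$. The second piece can often
be computed. Pirashvili \cite{P} did this for divided powers over
any commutative $\F_p$-algebra, and Djament and Touz\'e \cite{DT}
expressed it through generic cohomology over infinite perfect
fields. Such results describe $GL_n(R)$ only when $n$ is large
compared with the degree and the coefficients. For a fixed group
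there are comparison theorems in all degrees over large finite
fields \cite{CPSK} and over the integers of a finite extension of
$\Q_p$ \cite{L}; see also \cite{DL}.

We show that over perfectoid rings the separation into two pieces
holds for every split reductive group $G$ and in every degree, and
we compute the second piece. Let $R$ be a perfectoid ring without
$p$-torsion, for example the ring of integers of $\mathbb C_p$.
Fontaine's first order thickening of $R$ gives a class
$u\in\H^2(G(R),\g\t R)$, where $\g$ is the Lie algebra of $G$. One
can substitute $u$ in any equivariant polynomial map from $\g$ to a
representation $M$. Theorem \ref{main} says that the resulting map
$$\H^\bu(G(R),R)\t_{(\Sym\g^*)^G}(M\t\Sym\g^*)^G\longrightarrow
\H^\bu(G(R),M\t R),$$
defined after inverting $p$, is an isomorphism. The $p$-completed
MacLane homology of $R$ has one generator in each even degree
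\cite[Theorem 6.1]{BMS}. For $GL_n$ and its adjoint representation
our theorem gives the generators $1,u,\dots,u^{n-1}$, so it is an
unstable form of B\"okstedt periodicity. Theorem \ref{generic}
treats coefficients over the residue field of a non-discrete
valuation ring, of equal or mixed characteristic. There the second
piece is the generic cohomology of \cite{CPSK}.

Both proofs rest on excision outside the stable range: $G$ acts
trivially on the cohomology of the congruence subgroup, or Lie
algebra, of a suitable idempotent ideal. For $GL_\infty$ this goes
back to Suslin and Wodzicki \cite{SW}, and \cite{I} treats $GL_n$
for large $n$. We obtain it from a short argument with $SL_2$, and
pass to general ideals by a simplicial resolution, as in \cite{P}.

The results have three limitations. We do not compute the untwisted
factor. We do not determine the $p$-torsion in Theorem \ref{main}.
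Finally, our cochains are uniformly continuous. We have not been
able to prove the same statements for the discrete group $G(R)$.

\section{When a weight has to be zero}
Throughout, $G$ is a split connected reductive group over $\Z$ with
a split maximal torus and Lie algebra $\g$. For a commutative ring
$J$, with or without unit, we put $\g_J=\g\t J$. A root $\beta$ has
a root vector $e_\beta$, a root subgroup $x_\beta$ and a coroot
$\beta^\vee$. For a nonzerodivisor $s$ we let $c_\pm$ be conjugation
by $\beta^\vee(s)^{\pm1}$. It fixes the torus and multiplies the
coordinate of a root $\gamma$ by
$s^{\pm\langle\gamma,\beta^\vee\rangle}$. These exponents lie
between $-3$ and $3$, and they are $\pm2$ for $\gamma=\beta$.

\begin{Le}\label{seven} Let $s$ be a nonzerodivisor in a commutative
$\Q$-algebra $S$. Then for all $j$ the map
$\H_j(\g_{s^7S},\Q)\to\H_j(\g_{sS},\Q)$ vanishes in every nonzero
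weight.
\end{Le}

\begin{proof} We prove the dual statement. Let
$\alpha\in\H^j(\g_{sS},\Q)$ have weight $\mu\ne0$. Since $\mu$ is in
the root lattice, there is a root with
$\langle\mu,\beta^\vee\rangle<0$. The inclusion factors as
$$\g_{s^7S}\xrightarrow{c_-}\g_{s^4S}\xrightarrow{c_+}\g_{sS}.$$
The class $c_+^*\alpha$ has weight $\mu$. It is killed by $e_\beta$,
because $c_+(e_\beta)=s^2e_\beta$ lies in $\g_{sS}$ and inner
derivations act by zero on cohomology. But $\H^j(\g_{s^4S},\Q)$ has
finitely many weights. In an $\mathfrak{sl}_2$-module with finitely
many weights, a vector of negative weight killed by $e$ is zero.
Hence $c_+^*\alpha=0$.
\end{proof}

To repeat this argument for groups we need a finite substitute for
$\mathfrak{sl}_2$. We put $k=\overline{\F}_p$ and write $W(-)$ for
Witt vectors. The group $\F_q^\times$ is embedded in the diagonal
torus of $SL_2(W(\F_q))$ by Teichm\"uller representatives.

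\begin{Le}\label{finite} Given $D$, the following holds for all large
$f$, with $q=p^f$. Let $X$ be a representation of
$SL_2(W(\F_q)/p^l)$ over $k$, for any $l$, in which at most
$(2f+1)^D$ characters of $\F_q^\times$ occur. Suppose $v_+,v_-\in X$
are nonzero eigenvectors with the same character $\chi$, fixed by the
upper and by the lower unipotent subgroup respectively. Then
$\chi=1$.
\end{Le}

\begin{proof} The module generated by $v_+$ has a simple quotient. A
normal $p$-subgroup acts trivially on it, so it is a simple
$SL_2(\F_q)$-module. Hence it is the tensor product of the Frobenius
twists $\Sym^{\lambda_j}(k^2)^{(j)}$, where the $\lambda_j$ are the
$p$-adic digits of some $0\le\lambda\le q-1$. Its unipotent
invariants form a line of weight $\lambda$, so $\chi(z)=z^\lambda$.

Let $\lambda$ have $e$ nonzero digits. Among the weights are the
$2^e$ integers $\lambda-2\sum_{j\in J}p^j$, where $J$ runs over the
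sets of positions of nonzero digits. At most three of them lie in
one class modulo $q-1$. Thus $2^e\le3(2f+1)^D$, which forces $e<f/2$
for large $f$. In the same way $\chi(z)=z^{-\lambda'}$, where
$\lambda'$ has $e'<f/2$ nonzero digits. If $\chi\neq1$, then
$\lambda+\lambda'=q-1$. In this case the digits are complementary
and $e+e'\ge f$, a contradiction.
\end{proof}

Let $V$ be a complete valuation ring of rank one, with non-discrete
value group and residue field $k$. It is a $W(k)$-algebra, of
characteristic $0$ or $p$. For $s$ in the maximal ideal let $G(s)$
be the kernel of $G(V)\to G(V/s)$. Fix $t\ne0$ in the maximal ideal
and let $P_m$ be the kernel of $G(V/t^m)\to G(k)$.

\begin{Pro}\label{excision} Let $G$ be semisimple and simply
connected. Then for all $i$ and $m\geq1$ the group $G(k)$ acts
trivially on the image of $\H^i(P_m,k)\to\H^i(P_{m+1},k)$.
\end{Pro}

\begin{proof} Choose $q>3$ as in Lemma \ref{finite} for $D=3i$. Let
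$\beta$ be a root and let $\alpha\in\H^i(P_m,k)$ be an eigenvector
of $\beta^\vee(\F_q^\times)$ with character $\chi\ne1$. We claim that
$\alpha$ dies on $P_{m+1}$.

Take $s$ in the maximal ideal such that $s^7$ divides $t$, and put
$P'=G(s^4)/G(s^3t^m)$. Congruence subgroups lie in the big cell, so
the projection of $G(s^7)/G(t^{m+1})$ to $P_m$ has the two
factorizations
$$G(s^7)/G(t^{m+1})\xrightarrow{c_\mp}P'\xrightarrow{c_\pm}P_m.$$
The copy of $SL_2(W(\F_q))$ attached to $\beta$ acts on
$X=\H^i(P',k)$ through some $SL_2(W(\F_q)/p^l)$. The class
$c_\pm^*\alpha$ has character $\chi$. It is fixed by
$x_{\pm\beta}(a)$ for all $a\in V$, since $x_{\pm\beta}(s^2a)$ acts
on $P_m$ by an inner automorphism.

The group $P'$ has a finite central series whose quotients
$Q=\g\t(aV/bV)$ are $\F_q$-vector spaces. The characters on
$Q\t_{\F_p}k$ have the form $z^{np^j}$ with $|n|\le3$. Since $Q$ is
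elementary abelian, a character on $\H_r(Q,k)$ is a product of at
most $r$ of these. By the Hochschild--Serre spectral sequence, the
exponent of any character on $X$ is a sum of at most $3i$ terms
$\pm p^j$. So there are at most $(2f+1)^{3i}$ characters, and Lemma
\ref{finite} shows that one of the classes $c_\pm^*\alpha$ is zero.
Hence $\alpha$ dies on $G(s^7)/G(t^{m+1})$. The union of these groups
is $P_{m+1}$, and cohomology over $k$ is dual to homology. This
proves the claim.

Thus every $\beta^\vee(\F_q^\times)$ acts trivially on the image. The
normal closure of these subgroups contains all root subgroups, which
generate $G(k)$.
\end{proof}

{\bf Remark}. Conjugation by an unbounded diagonal element is the
idea behind the Mautner phenomenon. Calegari and Emerton \cite{CaE}
use such elements to show that the action on the completed homology
of $SL_n(\Z)$ is trivial for large $n$. Here the scarcity of weights
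replaces the stable range.

\section{Lie algebra cohomology with twisted coefficients}
By a \emph{lattice} we mean a $p$-adically complete torsion free
$\Z_p$-module, of any rank. It is the completion of a free module.
An $R$-lattice is an $R$-module which is a lattice. Lie algebra
cochains $C^\bu$ are alternating and $\Z_p$-multilinear, unless
another ground ring is specified. We always invert $p$ after forming
cochains.

\begin{Le}\label{nak} Let $D$ be a complex of lattices. If
$p^a\H^j(D/p^n)=0$ for some $n>a$, then $p^a\H^j(D)=0$.
\end{Le}

\begin{proof} For a cocycle $z$ we have $p^az=dy+p^{n-a}(p^az')$, and
$z'$ is again a cocycle. Repeating this we get
$p^az=d(y+p^{n-a}y'+\cdots)$.
\end{proof}

In what follows $B$ is a perfect $\F_p$-algebra and $W=W(B)$.

\begin{Pro}\label{perfect} Let $B'\to B$ be an augmented perfect
$B$-algebra which is free as a $B$-module. Let $I$ be the kernel of
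$W(B')\to W$ and let $L$ be a $W$-lattice. Then for all $c\geq 0$ the
cohomology
$$\H^\bu(\g_I,\hom_W(\g_I^{\t c},L))[1/p],$$
taken over $W$, is concentrated in weight zero. Hence $\g$ acts
trivially on it.
\end{Pro}

\begin{proof} Put $A=\Z[y_1,\dots,y_c]/(y_1,\dots,y_c)^2$. Up to a
shift, the complex in question is the summand of
$C^\bu(\g_{A\t I},L)$ of degree one in each $y_\nu$. So it suffices
to show that $C^\bu(\g_{A\t I},L)[1/p]$ is acyclic in nonzero
weights. For a set $X$, let $\Sigma_X$ be the semigroup of
nonconstant monomials in $X$ with exponents in $\N[1/p]$. It is the
free uniquely $p$-divisible commutative semigroup on $X$.

{\bf Step 1. The homology of $\g\t A\t\Q[\Sigma_X]$ has weight
zero}. We may assume that $X$ is finite and use induction. Take
$x\in X$ and let $J$ be the ideal generated by all $x^{1/p^n}$. By
Lemma \ref{seven} with $s=x^{1/p^n}$, the homology of $\g_J$ has
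weight zero. The quotient Lie algebra is
$\g\t A\t\Q[\Sigma_{X\setminus x}]$. Since the coefficient ring
equals its square, this quotient is generated by root vectors and by
elements coming from the center of $\g$. The former act by zero on
$\H_\bu(\g_J)$ because they change the weight, and the latter commute
with $\g_J$. So the Hochschild--Serre spectral sequence starts from a
tensor product of two spaces of weight zero.

{\bf Step 2. The case $B'=B[X^{1/p^\infty}]$}. Let $K_j(\Sigma)$ be
the part of nonzero weight in $\Lambda^j(\g\t A\t\Z[\Sigma])$. We
regard $K_\bu$ as a complex of functors on the category of the
semigroups $\Sigma_X$. The functor $K_j$ is a quotient of a finite sum
of copies of $\Z[\Sigma^j]=\Z[\hom(\Sigma_{\{1,\dots,j\}},\Sigma)]$,
and rationally it is a direct summand. So $K_\bu\t\Q$ consists of
projective functors, and by Step 1 it has a natural contracting
homotopy. In each degree the homotopy is determined by its values on
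finitely many elements. Its denominators are therefore bounded
independently of $X$, and $\hom(K_\bu(\Sigma_X),L)[1/p]$ is acyclic.
This is the required complex, since $I$ is the completion of
$W[\Sigma_X]$ and $L$ is complete.

{\bf Step 3. The general case}. Take the cotriple resolution of $B'$
by the free augmented perfect algebras $B[X^{1/p^\infty}]$, and let
$I_\bu\to I$ be the corresponding ideals in the Witt vectors. This
augmented complex is exact modulo $p$, hence exact by Lemma
\ref{nak}. Its terms are summands of completions of free
$W$-modules, so it splits. Thus $I_\bu\to I$ is a homotopy
equivalence of simplicial $W$-modules, and it stays one after
applying any functor. It follows that $C^j(\g_{A\t I_\bu},L)$ is a
resolution of $C^j(\g_{A\t I},L)$ for each $j$. Step 2 and the
spectral sequence of this first quadrant double complex finish the
proof.
\end{proof}

From now on $B'=B\t_{\F_p}B$, augmented by multiplication. Then
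$S=W(B')$ is the completion of $W\t_{\Z_p}W$. We view it as a
$W$-algebra through the first factor, so that $S=W\oplus I$. A
$\Z_p$-multilinear map from $\g_W$ to a $W$-lattice is the same as a
$W$-multilinear map from $\g_S$. A \emph{representation} is an
algebraic representation of $G$ on a free $\Z_p$-module of finite
rank.

\begin{Co}\label{vanish} Let $N$ be a representation with $N^G=0$
and let $L$ be a $W$-lattice. Let $\g_S$ act on $N\t L$ through
$S\to W$. Then, over $W$,
$$\H^\bu(\g_S,\hom_W(\Sym^c\g_I,N\t L))[1/p]=0,\ \ c\geq 0.$$
In particular $\H^\bu(\g_W,N\t L)[1/p]=0$ over $\Z_p$.
\end{Co}

\begin{proof} The spectral sequence of the ideal $\g_I\subset\g_S$ has
$E_2^{ab}=\H^a(\g_{\Q_p},N\t X^b)$, where $X^b$ is a summand of the
trivial module of Proposition \ref{perfect}. These groups vanish by
Whitehead's theorem, since $N[1/p]$ is semisimple and has no
invariants.
\end{proof}

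Now let $\xi\in W$ be an element whose image in $B$ is a
nonzerodivisor, and put $R=W/\xi$. This ring is a lattice. Every
perfectoid ring without $p$-torsion has this form, with $B$ its tilt
\cite[Section 4]{BMS}. Choose a $\Z_p$-linear section $\sigma$ of
$W\to R$ and define
$$b_0:\g_W\to\g_R,\qquad b_0(x)=(x-\sigma\bar x)/\xi\bmod\xi.$$
The coboundary of $b_0$ vanishes when one argument is divisible by
$\xi$. It is therefore inflated from a cocycle
$v\in C^2(\g_R,\g_R)$.

Let $M$ be a representation. Kostant's theorem \cite{K} says that
$(M\t\Sym\g^*)^G[1/p]$ is a free graded module over the invariant
polynomials. Its rank $d$ is the dimension of the zero weight space
of $M$. We fix a homogeneous basis $f_1,\dots,f_d$. The degrees
$m_1,\dots,m_d$ are the \emph{generalized exponents} of $M$. After
rescaling, $f_\nu$ is given by an equivariant symmetric multilinear
map $\g^{\t m_\nu}\to M$. For a class $w$ of degree two with
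coefficients in $\g_R$, we let $f_\nu(w)$ be the image of the cup
power $w^{m_\nu}$. It has coefficients in $M\t R$.

\begin{Th}\label{lie} For every $R$-lattice $L$, the products with
the classes $f_\nu(v)$ give an isomorphism
$$\bigoplus_{\nu=1}^d\H^{\bu-2m_\nu}(\g_R,L)[1/p]\cong
\H^\bu(\g_R,M\t L)[1/p].$$
\end{Th}

\begin{proof} Let $E$ be $L$ or $M\t L$, and put
$\mathcal P^b(E)=\hom_{\Z_p}(\Sym^b\g_W,E)$. Consider the differential
graded ring $W[\epsilon]=W\oplus W\epsilon$, with $\epsilon$ of
degree one and $d\epsilon=\xi$. The map $W[\epsilon]\to R$ is a
homotopy equivalence of complexes of $\Z_p$-modules. Filtering
cochains by the number of arguments, we see that
$C^\bu(\g_R,E)[1/p]$ maps quasi-isomorphically, and compatibly with
products, to the cochain complex of $\g\t W[\epsilon]$. In degree
$n$ the latter is
$$\bigoplus_{a+2b=n}C^a(\g_W,\mathcal P^b(E))[1/p].$$
Its differential is the sum of the Chevalley--Eilenberg differential
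of $\g_W$ and a term induced by $\xi$, which raises $b$ by one.

Let $\tau\in\mathcal P^1(\g_R)$ be the projection $\g_W\to\g_R$. It
is a cocycle, and the total differential of $b_0$ is $v\pm\tau$. So
we may replace $v$ by $\tau$. Up to nonzero scalars, our map is then
multiplication by the polynomials $f_\nu$. Filtering by $b$, we are
reduced to showing that
$$F=(f_\nu):\bigoplus_\nu\mathcal P^{b-m_\nu}(L)\to
\mathcal P^b(M\t L)$$
induces an isomorphism on $\H^\bu(\g_W,-)[1/p]$.

We rewrite all cochains as $W$-multilinear cochains on $\g_S$, so
that $\mathcal P^b(E)=\hom_W(\Sym^b\g_S,E)$. The powers of the ideal
generated by $\g_I$ in $\Sym\g_S$ give a finite filtration of this
module. It is stable under $\g_S$, and its quotients are
$$\Sym^{b-c}\g^*\t\hom_W(\Sym^c\g_I,E),\ \ 0\le c\le b,$$
after inverting $p$. The map $F$ respects the filtration. On the
quotients it is induced by
$$(f_\nu):\bigoplus_\nu\Sym^{b-c-m_\nu}\g^*_{\Q_p}\to
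M\t\Sym^{b-c}\g^*_{\Q_p}.$$
By Kostant's theorem this is an isomorphism on $G$-invariants. The
other isotypic components of the source and the target contribute
nothing to cohomology, by Corollary \ref{vanish}.
\end{proof}

\section{Application to group cohomology}
Let $\Gamma$ be a group with a decreasing sequence of normal
subgroups $\Gamma_m$. Let $E$ be a $p$-adically complete module such
that each $E/p^r$ is fixed by some $\Gamma_m$. We define
$\H^\bu(\Gamma,E)$ by the complex of \emph{uniformly continuous}
cochains
$$C^\bu(\Gamma,E)=\varprojlim_r\varinjlim_m
C^\bu(\Gamma/\Gamma_m,E/p^r).$$
For profinite groups this is continuous cohomology. If $E$ is a
lattice, then so are the $C^j(\Gamma,E)$, and
$C^\bu(\Gamma,E)/p^r=C^\bu(\Gamma,E/p^r)$. For $G(R)$ we use the
congruence subgroups of level $p^m$, and for $G(V)$ those of level
$t^m$.

Until Theorem \ref{main}, $R$ may be any commutative ring which is a
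lattice. A finite family of cocycles
$\theta_\nu\in C^{n_\nu}(G(R),M\t R)$, possibly empty, gives for each
subgroup $\Gamma$ and each $R$-lattice $L$ a cup product map
$$\bigoplus_\nu C^{\bu-n_\nu}(\Gamma,L)\to C^\bu(\Gamma,M\t L).$$
We denote its cone by $D(\Gamma,L)$.

\begin{Le}\label{hs} Let $\Gamma\subset G(R)$ be a principal
congruence subgroup of $p$-power level. If $D(\Gamma,L)[1/p]$ is
acyclic in degrees $\le i$ for every $L$, then so is
$D(G(R),L)[1/p]$.
\end{Le}

\begin{proof} Put $Q=G(R)/\Gamma$ and consider the double complex of
uniformly continuous $G(R)$-equivariant functions
$Q^{a+1}\times G(R)^{b+1}\to E$. For fixed $b$ it is a resolution of
the homogeneous $b$-cochains of $G(R)$. A contraction inserts the
image of $g_0$ among the variables in $Q$. For fixed $a$ it is the
complex of uniformly continuous $\Gamma$-equivariant functions
$G(R)^{\bu+1}\to E^{Q^a}$. A choice of coset representatives gives a
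uniformly continuous equivariant retraction $G(R)\to\Gamma$. So this
complex restricts by a homotopy equivalence to
$C^\bu(\Gamma,E^{Q^a})$. The augmentation and the restriction commute
with cup product by $\theta_\nu$ in the variables from $G(R)$. We
obtain a convergent spectral sequence
$$E_1^{ab}=\H^b(D(\Gamma,L^{Q^a}))\Longrightarrow
\H^{a+b}(D(G(R),L)),$$
and the product $L^{Q^a}$ is again an $R$-lattice.
\end{proof}

Next we need Lazard's comparison theorem \cite{L} in infinite rank.
For finite rank see also \cite{HKN}, and \cite{B}, where it is
formulated up to isogeny. Fix $n\ge4$, put $\h=p^n\g_R$, and let
$\Gamma$ be the congruence subgroup of level $p^{n+2}$. For $l\geq 2$
the exponential identifies $p^l\h$, with the Campbell--Hausdorff
product, and the congruence subgroup of level $p^{n+l}$. Since
$[\h,\h]\subset p^n\h$, we have
\begin{equation}\label{bch}
\log(\exp x\,\exp y)\equiv x+y\pmod{p^{l+n}\h},\qquad
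x\in p^2\h,\ y\in p^l\h,
\end{equation}
and likewise for the product in the other order. In particular
$\ell=p^{-2}\log:\Gamma\to\h/p^n$ is a homomorphism. Choose an
ordered basis of the free $\Z/p^n$-module $\h/p^n$. For an
alternating form $\omega$, let $\tilde\omega$ be the multilinear form
which agrees with $\omega$ on increasing sequences of basis vectors
and is zero on the other sequences.

\begin{Le}\label{modp} For any $\Z/p^n$-module $E$ with trivial
action, the map
$$\hom(\Lambda^j(\h/p^n),E)\to\H^j(\Gamma,E),\qquad
\omega\mapsto\tilde\omega(\ell(g_1),\dots,\ell(g_j)),$$
is an isomorphism.
\end{Le}

\begin{proof} By the five lemma we may assume that $pE=0$. We follow
the computation for finite groups in \cite{BP}. The cohomology of a
discrete group with coefficients in $\F_p$ is the dual of its
homology. So it is a profinite vector space, and the differentials
below are continuous. All tensor constructions on such spaces are
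completed.

Put $\Pi_m=\Gamma/\exp(p^{2+2m}\h)$ and $Y=\hom(\h,\F_p)$. By
\eqref{bch}, the kernel $Z_m$ of $\Pi_{m+1}\to \Pi_m$ is central and
isomorphic to $\h/p^2$, and its preimage in $\Pi_{m+2}$ is isomorphic
to $\h/p^4$. Pushing out the extension $\Pi_{m+1}\to \Pi_m$ gives a
map $\kappa_m:Y\to\H^2(\Pi_m,\F_p)$. The cohomology of the free
$\Z/p^2$-module $Z_m$ is $\Lambda Y\t\Sym Y$, and the polynomial
generators are the restrictions of the classes $\kappa_{m+1}(y)$. We
claim that
$$\H^\bu(\Pi_m,\F_p)=\Lambda Y\t\Sym(\kappa_mY),\ \ m\ge1,$$
with $\kappa_m$ injective and $\Lambda Y$ inflated from $\Pi_1=Z_0$.
This holds for $m=1$. In the spectral sequence of
$Z_m\to \Pi_{m+1}\to \Pi_m$, the polynomial generators of the fibre
are permanent cycles, and its exterior generators transgress to
$\pm\kappa_m(y)$. So $d_2$ is a Koszul differential and
$E_3=\Lambda Y\t\Sym(\kappa_{m+1}Y)=E_\infty$. The claim follows.

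Inflation to $\Pi_{m+1}$ kills $\kappa_mY$. Dually, the tower
$\H_j(\Pi_m,\F_p)$ is pro-isomorphic to $\Lambda^j(\h/p)$, by the map
dual to the cup product of elements of $Y$. It remains to apply
$\hom(-,E)$.
\end{proof}

Let $U$ be the $p$-completed enveloping algebra of $\h$ over $\Z_p$.
It is a lattice by the Poincar\'e--Birkhoff--Witt theorem. For
$E=M\t L$, let $C^\bu(U,E)$ be the normalized bar complex of
multilinear maps $U^j\to E$. Antisymmetrization
$C^\bu(U,E)\to C^\bu(\h,E)$ respects products in cohomology. It is a
quasi-isomorphism modulo $p$ \cite[Chapter XIII]{CE}, hence a
quasi-isomorphism by Lemma \ref{nak}. The exponential series gives a
uniformly continuous homomorphism $\rho$ from $\Gamma$ to the
group-like elements of $U$, compatible with the actions on $E$. So we
get a map $\rho^*:C^\bu(U,E)\to C^\bu(\Gamma,E)$, which respects
products. Note also that $C^\bu(\g_R,E)[1/p]=C^\bu(\h,E)[1/p]$.

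\begin{Pro}\label{lazard} If $4i+2<n$, then $\rho^*$ induces an
isomorphism $\H^i(\g_R,E)[1/p]\cong\H^i(\Gamma,E)[1/p]$.
\end{Pro}

\begin{proof} Modulo $p^n$ the Lie algebra $\h$ is abelian and acts by
zero on $E$. Hence $U/p^n=\Sym(\h/p^n)$, and the cohomology of
$C^\bu(U,E)/p^n$ is $\hom(\Lambda^\bu(\h/p^n),E/p^n)$. A form $\omega$
of degree $j$ is represented by $\tilde\omega\circ\pi^{\t j}$, where
$\pi$ takes the linear term. Since $\pi\rho=p^2\ell$, Lemma
\ref{modp} identifies the map induced by $\rho^*$ on $\H^j$ modulo
$p^n$ with multiplication by $p^{2j}$. So the cone $D$ of $\rho^*$
satisfies $p^{4j+2}\H^j(D/p^n)=0$. By Lemma \ref{nak} the groups
$\H^j(D)$ are torsion for $j\le i$.
\end{proof}

We return to $R=W/\xi$ and put $\tilde R=W/\xi^2$. Since $G$ is
smooth, there is an extension
$$0\to\g_R\to G(\tilde R)\to G(R)\to1,$$
and it has set-theoretic sections compatible with all reductions
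modulo $p^m$. It therefore defines a class $u\in\H^2(G(R),\g_R)$.

\begin{Th}\label{main} Let $G$ be a split reductive group, $M$ a
representation and $B$ a perfect $\F_p$-algebra.

(a) Let $R=W(B)/\xi$, where $\xi$ is a nonzerodivisor modulo $p$. For
example, $R$ may be any perfectoid ring without $p$-torsion. Then for
all $i$ and every $R$-lattice $L$, the products with the classes
$f_\nu(u)$ give an isomorphism
$$\bigoplus_{\nu=1}^d\H^{i-2m_\nu}(G(R),L)[1/p]\cong
\H^i(G(R),M\t L)[1/p].$$

(b) Let $R=W(B)$ and $M^G=0$. Then $\H^\bu(G(R),M\t L)[1/p]=0$ for
every $R$-lattice $L$.
\end{Th}

\begin{proof} Fix $i$ and take $n>4i+6$. For (a) we first show that
$\rho^*v=-u$ in $\H^2(\Gamma,\g_R)$. Define $\tilde\h$, $\tilde U$,
$\tilde\Gamma$ and $\tilde\rho$ using $\tilde R$ in place of $R$. The
cochain $b_0$ descends to $\tilde\h$, and its coboundary is the
inflation of $v$. Antisymmetrization is a quasi-isomorphism on the
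cones of the inflation maps. So there are a cocycle
$c\in C^2(U,\g_R)$ representing $v$ and a cochain
$b\in C^1(\tilde U,\g_R)$ such that $db$ is the inflation of $c$, and
$b=b_0$ on the kernel $\mathfrak k$ of $\tilde\h\to\h$. The equation
for $db$ shows that $b$ kills products of two or more elements of
$\mathfrak k$. Hence $\beta=b\circ\tilde\rho$ restricts to the
inclusion into $\g_R$ on the kernel of $\tilde\Gamma\to\Gamma$. Also
$d\beta$ is the inflation of $\rho^*c$, so
$\beta(zg)=z+\beta(g)$ for $z$ in this kernel. Take the section
$s=\exp\circ\,\sigma\circ\log$ of $\tilde\Gamma\to\Gamma$ and write
$s(g)s(h)=u(g,h)s(gh)$. Then
$$d(\beta\circ s)(g,h)=\rho^*c(g,h)+\beta(s(g)s(h))-\beta(s(gh))
=\rho^*c(g,h)+u(g,h),$$
as required.

It follows that $\rho^*f_\nu(v)=\pm f_\nu(u)$ on $\Gamma$. Let
$\theta_\nu$ be cocycles representing the classes $f_\nu(u)$. By
Theorem \ref{lie} and Proposition \ref{lazard}, the products with the
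$\theta_\nu$ give an isomorphism for $\Gamma$ in degrees $\le i+1$,
after inverting $p$. So $D(\Gamma,L)[1/p]$ is acyclic in degrees
$\le i$ for every $L$, and Lemma \ref{hs} gives (a). Part (b) follows
in the same way from Corollary \ref{vanish}, using the empty family
of cocycles.
\end{proof}

\begin{Co} Let $R$ be as in (a), and suppose that $d>0$. Let $m$ be
the smallest generalized exponent of $M$. Then
$\H^i(G(R),M\t R)[1/p]$ is zero for $i<2m$. For $i=2m$ it is a free
$R[1/p]$-module whose rank is the multiplicity of $m$.
\end{Co}

\begin{Exm} The covariants of the adjoint representation of $GL_n$
have the basis $1,x,\dots,x^{n-1}$. Hence
$\H^\bu(GL_n(R),\mathfrak{gl}_n(R))[1/p]$ is free over the untwisted
cohomology on $1,u,\dots,u^{n-1}$. For $SL_2$ the representation
$\Sym^{2m}$ has the single exponent $m$, so for all $i$ and $m$
$$\H^i(SL_2(R),\Sym^{2m}R^2)[1/p]\cong\H^{i-2m}(SL_2(R),R)[1/p].$$
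For $m>0$ the left hand side would be zero if $R$ were the ring of
integers of a finite extension of $\Q_p$, by the theorems of Lazard
and Whitehead.
\end{Exm}

Finally we consider coefficients in characteristic $p$. Let $G$ be
semisimple and simply connected, and let $N$ be a finite dimensional
rational $G_k$-module. By \cite{CPSK}, for fixed $a$ the groups
$\H^a(G(\F_q),N)$ stabilize as $q$ grows. Their stable value is the
\emph{generic cohomology} $\H^a_{\sf gen}(G,N)$, that is, the rational
cohomology of a high Frobenius twist of $N$. It is finite dimensional
and equals $\H^a(G(k),N)$. It vanishes for $N=k$ and $a>0$.

\begin{Th}\label{generic} Let $G$ and $N$ be as above. Let $V$ be a
complete valuation ring of rank one, of characteristic $0$ or $p$,
with non-discrete value group and residue field $k=\overline\F_p$.
Then inflation and cup product give an isomorphism
$$\H^\bu(G(V),k)\t_k\H^\bu_{\sf gen}(G,N)\cong\H^\bu(G(V),N).$$
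\end{Th}

\begin{proof} The colimit of the spectral sequences of
$P_m\to G(V/t^m)\to G(k)$ has the form
$$E_2^{ab}=\varinjlim_m\H^a(G(k),N\t\H^b(P_m,k))\Longrightarrow
\H^{a+b}(G(V),N).$$
In the colimit we may replace each $\H^b(P_m,k)$ by its image in the
next term. By Proposition \ref{excision} these images are trivial
modules. Since $\H^a(G(k),N)$ is finite dimensional, we get
$$E_2^{ab}=\H^a_{\sf gen}(G,N)\t X^b,\qquad
X^b=\varinjlim_m\H^b(P_m,k).$$
For $N=k$ this shows that $\H^b(G(V),k)\to X^b$ is an isomorphism.
For general $N$ the $E_2$-term is therefore spanned by products of
permanent cycles. So it equals $E_\infty$, and the cup product map is
an isomorphism.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} A. Beilinson, Relative continuous $K$-theory and cyclic
homology, M\"unster J. Math. 7 (2014), 51--81.

\bibitem{BMS} B. Bhatt, M. Morrow and P. Scholze, Topological
Hochschild homology and integral $p$-adic Hodge theory, Publ. Math.
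IH\'ES 129 (2019), 199--310.

\bibitem{BP} W. Browder and J. Pakianathan, Cohomology of uniformly
powerful $p$-groups, Trans. Amer. Math. Soc. 352 (2000), 2659--2688.

\bibitem{CaE} F. Calegari and M. Emerton, Homological stability for
completed homology, Math. Ann. 364 (2016), 1025--1041.

\bibitem{CE} H. Cartan and S. Eilenberg, Homological algebra,
Princeton University Press, 1956.

\bibitem{CPSK} E. Cline, B. Parshall, L. Scott and W. van der Kallen,
Rational and generic cohomology, Invent. Math. 39 (1977), 143--163.

\bibitem{DT} A. Djament and A. Touz\'e, Homology of strict polynomial
functors over $\F_p$-linear additive categories, arXiv:2407.10502.

\bibitem{DL} A. Dotto and B. V. Le Hung, Cohomology of $p$-adic
Chevalley groups, arXiv:2507.13500.

\bibitem{DM} B. Dundas and R. McCarthy, Stable $K$-theory and
topological Hochschild homology, Ann. of Math. 140 (1994), 685--701.

\bibitem{FP} V. Franjou and T. Pirashvili, Stable $K$-theory is
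bifunctor homology (after A. Scorichenko), Panor. Synth\`eses 16
(2003), 107--126.

\bibitem{HKN} A. Huber, G. Kings and N. Naumann, Some complements to
the Lazard isomorphism, Compos. Math. 147 (2011), 235--262.

\bibitem{I} R. Iwasa, Homology pro stability for Tor-unital pro
rings, arXiv:1610.04998.

\bibitem{K} B. Kostant, Lie group representations on polynomial
rings, Amer. J. Math. 85 (1963), 327--404.

\bibitem{L} M. Lazard, Groupes analytiques $p$-adiques, Publ. Math.
IH\'ES 26 (1965).

\bibitem{P} T. Pirashvili, Twisted Hochschild homology and MacLane
homology, arXiv preprint, March 2007.

\bibitem{PW} T. Pirashvili and F. Waldhausen, Mac Lane homology and
topological Hochschild homology, J. Pure Appl. Algebra 82 (1992),
81--98.

\bibitem{SW} A. Suslin and M. Wodzicki, Excision in algebraic
$K$-theory, Ann. of Math. 136 (1992), 51--122.
\end{thebibliography}

\end{document}
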